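# The error exponent in the isotropic shape theorem tends to zero in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in isotropic first passage percolation on $\mathbb R^d$ with finite range of dependence, the error in the asymptotic shape theorem is at most $|x|^{\chi}$ for every $\chi>C_0(\log d)^{-1/3}$, where $C_0$ is an absolute constant. In particular, the fluctuation exponent tends to zero as the dimension grows. The proof bends the random medium by piecewise rigid motions and applies the van den Berg–Kesten–Reimer inequality to the resulting near-geodesics. We deduce that every horofunction is linear up to a small power of the distance. We also prove the same fluctuation bound for directed polymers with Gaussian steps, at every temperature.

## 1. Introduction

First passage percolation, which goes back to Hammersley and Welsh [12], studies random metrics at large scales. Its first-order theory is very general. Björklund [9] showed that every ergodic random semimetric on $\mathbb Z^d$ with distances in $L^{d,1}$ differs from a deterministic seminorm by $o(|x|)$. He also obtained an error term and a description of the horofunctions, but only for semimetrics given by Hilbert space cocycles.

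For path metrics with short-range dependence, the error is expected to be of order $|x|^{\chi}$, where $\chi$ depends only on $d$ and equals $1/3$ in the plane. Physicists have long disagreed on whether $\chi$ vanishes beyond some finite dimension or merely tends to zero. Even the weaker prediction has remained open; see [6].

The known upper bounds start from the exponent $1/2$ of Kesten [14] and Alexander [1]. Benjamini, Kalai and Schramm [8] gained a logarithm in the variance. For rotationally invariant models, a small power was recently gained by Basu, Sidoravicius and Sly [7] in the plane, and by Armstrong and Bou-Rabee [3] in every dimension. We know of no earlier bound that tends to zero with the dimension.

In this paper, we prove such a bound for rotationally invariant models. Let $\mathbb P$ be the product Lebesgue measure on $X=[0,1]^{\mathbb Z^d}$. An *isotropic random metric* is a measurable family of length metrics $\rho=\rho_\xi$, $\xi\in X$, on $\mathbb R^d$ with the following properties, for some finite $\Lambda$ and $r$:

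1. (ellipticity) $\Lambda^{-1}|x-y|\le\rho_\xi(x,y)\le\Lambda|x-y|$ for all $\xi,x,y$;
2. (isotropy) $\rho(g\,\cdot,g\,\cdot)$ has the same law as $\rho$ for every orientation-preserving isometry $g$;
3. (locality) for $z\in\mathbb Z^d$, the restriction of $\rho$ to the pairs with $x\in z+[0,1]^d$ and $|x-y|\le1$ depends only on the $\xi_{z'}$ with $|z'-z|\le r$.

The basic example is Riemannian first passage percolation,
$$\rho(x,y)=\inf_{\gamma:x\to y}\int_\gamma F(\Phi)\,ds .$$
Here $F:\mathbb R\to[\Lambda^{-1},\Lambda]$ is continuous, and $\Phi$ is a Poisson process or a white noise convolved with a smooth radial function of compact support.

By subadditivity and isotropy, $\mathbb E\rho(0,x)/|x|$ converges to its infimum $\mu>0$ as $|x|\to\infty$. Our main result is the following.

**Theorem 1.1 (Rate in the shape theorem).** *There is an absolute constant $C_0$ with the following property. Let $d\ge2$ and $\chi_d=C_0(\log d)^{-1/3}$. For every isotropic random metric on $\mathbb R^d$ and every $\chi>\chi_d$, there is $c>0$ such that*
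$$\mathbb P\bigl(\,|\rho(0,x)-\mu|x||>|x|^{\chi}\bigr)\le \exp(-|x|^c)$$
*for all large $|x|$.*

Consequently $\operatorname{Var}\rho(0,x)=O(|x|^{2\chi})$, and almost surely $\rho(0,x)=\mu|x|+O(|x|^\chi)$. By (2.3) below, geodesics from $0$ to $x$ stay within $O(|x|^{(1+\chi)/2})$ of the segment, so the upper bound on the wandering exponent tends to $1/2$.

In Section 3 we describe the horofunctions (Theorem 3.1) and treat directed polymers (Theorem 3.2).

*Remark.* The constant $C_0$ does not depend on $\Lambda$ or $r$. It is large, however, so the theorem improves on $1/2$ only in very high dimensions. The proof uses a continuous symmetry and does not cover independent edge weights on $\mathbb Z^d$.

The idea of the proof is as follows. Suppose that slabs of width $L/d$ affect the distance by about $s$.

- A slab of width $L$ then affects it by $O(ds)$, except with probability exponentially small in $d$.
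- This is enough for a union bound over all transversal directions. Hence the squared deviation of a geodesic from its chord is $O(dLs)$.
- In one typical direction, the squared deviation is therefore only $O(Ls)$. Bending the medium in that direction produces a second, almost disjoint, path at extra cost $O(s)$.
- Two disjoint near-optimal paths force concentration.

Together these steps show that fluctuations grow very slowly from one scale to the next.

Several ingredients are borrowed. Comparing the cost of a transversal displacement with the fluctuations is the basis of the work on scaling relations in [15, 10, 5]. Mejane [16] used shear invariance to bound the wandering of polymers. The link between many near-optimizers and small variance is a theme of [11], and inductions on scales are used in [3, 7]. What we add is the gain of a factor $d$ described above, and an induction whose constants do not depend on the dimension.

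## 2. Isotropic first passage percolation

### 2.1. Conventions and tools

We multiply $\rho$ by a constant so that $\mu=1$. We enlarge $r$ so that the $\rho$-length of a curve depends only on the $\xi_z$ with $z$ within distance $r$ of the curve. Geodesics exist, and we fix a measurable choice of them. Events asserting the existence of paths are analytic, hence universally measurable.

A quantity is *negligible* if it is $O(\exp(-n^c))$ for some $c>0$. The letter $C$ and the symbol $O(\cdot)$ may depend on $d$, the model and the exponents. The constants $c_0,c_1,\dots$ are absolute.

Besides the Efron–Stein inequality, we use two results on product measures.

**Talagrand's inequality** [19]. Suppose that $f(\xi')\le f(\xi)+\sum_z a_z(\xi)1_{\{\xi_z\ne\xi'_z\}}$ for all $\xi,\xi'$, where $a_z\ge 0$ and $\sum_z a_z^2\le v$. Then $f$ deviates from its median by more than $u$ with probability at most $4e^{-u^2/(4v)}$.

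**The van den Berg–Kesten–Reimer inequality** ([18]; see [4] for continuous coordinates). Let $A\subset[0,1]^N$ be a Borel set. A set $S$ of coordinates *certifies* $A$ at $\xi$ if every configuration agreeing with $\xi$ on $S$ lies in $A$. The probability that two disjoint sets both certify $A$ is at most $\mathbb P(A)^2$.

### 2.2. Asymptotic shape theorems

We first reduce Theorem 1.1 to a self-improvement statement. For real $n\ge1$, put $T=\rho(0,ne_1)$. We call $\chi>0$ *admissible* if $\mathbb P(|T-n|>n^\chi)$ is negligible. The next two lemmas are standard; compare [1, 13].

**Lemma 2.1.** *If $0<\chi<1$ and $\mathbb P(|T-\mathbb ET|>n^\chi)$ is negligible, then every $\chi'>\chi$ is admissible.*

*Proof.* Let $f(n)=\mathbb ET$. By a union bound over a $1$-net, the expected $\rho$-distance from a point to the Euclidean sphere of radius $n$ around it is at least $f(n)-Cn^\chi$. A path from $0$ to $2ne_1$ must cross the two disjoint open balls of radius $n$ around its endpoints. Therefore $f(2n)\ge2f(n)-Cn^\chi$. Dividing by $2n$ and summing over dyadic multiples of $n$ gives $n\le f(n)\le n+Cn^\chi$. ∎

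**Lemma 2.2.** *Every $\chi>1/2$ is admissible.*

*Proof.* Let $a_z$ be $\Lambda$ times the Euclidean length of the part of the geodesic within distance $r$ of $z$. The geodesic is minimizing between its first and last visits to that ball, so $a_z\le C$. Also $\sum a_z\le Cn$. Thus Talagrand's inequality applies to $T$ with $v=Cn$, and Lemma 2.1 finishes the proof. ∎

For $0<\beta<1/2$, put
$$k=\lceil c_0\beta^{-2}\rceil,\qquad m=\lceil 10k/\beta\rceil,\qquad K=2^k,\qquad D=2^m. \tag{2.1}$$
The absolute constant $c_0\ge20$ is chosen at the end of Section 2.5. Note that $K>10^6$ and $D\ge K^{10}$.

**Theorem 2.3 (Self-improvement).** *Suppose that $d\ge D$ and that $\chi\in(\beta,3/5]$ is admissible. Then every $\chi'>\chi-\chi(\chi-\beta)/100$ is admissible.*

*Proof of Theorem 1.1.* Take $C_0=(22c_0)^{1/3}$ and $\beta=\chi_d$. By Lemma 2.2, we may assume that $\beta<1/2$. Then $m\le22c_0\beta^{-3}=\log d$, so $D\le d$. The infimum $\chi_*$ of the admissible exponents is at most $1/2$. If $\chi_*>\beta$, then Theorem 2.3, applied to $\chi$ slightly above $\chi_*$, gives a contradiction. ∎

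The rest of Section 2 proves Theorem 2.3. We fix $\beta$ and $\chi$ as in its statement, take $n$ large, and set
$$\delta=\chi/100,\qquad b=n^{5\chi/4},\qquad \alpha=n^{(\chi-1)/2+3\delta}.$$
Since $\chi\le3/5$, we have $b\le n^{3/4}$ and $\alpha b\le n^\chi$.

### 2.3. Bending the medium

Let $G$ be the event that
$$|\rho(p,q)-|p-q||\le|p-q|^\chi+n^{\chi/2}\qquad\text{for all }p,q\in B(0,n^2). \tag{2.2}$$
Then $\mathbb P(G^c)$ is negligible. Indeed, admissibility handles pairs of lattice points at distance at least $n^{\chi/3}$, and ellipticity handles closer pairs and rounding.

Write points as $(t,y)\in\mathbb R\times\mathbb R^{d-1}$, and let $\gamma$ be the geodesic from $0$ to $ne_1$. It lies in $B(0,\Lambda^2n)$. Suppose that $G$ holds and that $p=(t,y)$ precedes $q=(t',y')$ on $\gamma$. Then $|p|+|q-p|+|ne_1-q|\le n+Cn^\chi$, so $|q-p|\le t'-t+Cn^\chi$. Hence
$$t'\ge t-Cn^\chi,\qquad |y'-y|^2\le Cn^\chi(|t'-t|+n^\chi). \tag{2.3}$$

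For $t\in[0,n]$, let $(t,Y(t))$ be the first point of $\gamma$ with first coordinate $t$.

Consider a partition $0=t_0<\dots<t_N=n$ with $N\le d$ and gaps at least $n^{1-3\delta}$. Let $I$ be an interval whose endpoints are among the $t_j$. A *bend in $I$* is a continuous map $\varphi:[0,n]\to\mathbb R^{d-1}$ that vanishes outside the interior of $I$ and is affine on each $[t_{j-1},t_j]$, with slope $v_j$ satisfying $|v_j|\le\alpha$. Its *cost* is
$$\mathcal E_\varphi=\sum_{j=1}^N\Bigl(v_j\cdot\bigl(Y(t_j)-Y(t_{j-1})\bigr)+\tfrac12|v_j|^2(t_j-t_{j-1})\Bigr).$$

When a second configuration $\xi'$ is present, we write $\rho',T',\gamma',Y'$ for the corresponding objects.

**Lemma 2.4 (Bending lemma).** *For every bend $\varphi$ in $I$, there is a coupling $(\xi,\xi')$ of two copies of $\mathbb P$ such that $\xi_z=\xi'_z$ whenever $z_1\notin I$, and such that the following holds. If $\xi,\xi'\in G$, there is a path $\tilde\gamma$ from $0$ to $ne_1$ of $\rho'$-length at most*
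$$T+\mathcal E_\varphi+n^{0.9\chi},$$
*and every point $(t,y)$ of $\tilde\gamma$ with $t\in[0,n]$ satisfies $y=Y(t)+\varphi(t)+O(b)$.*

*Proof.* Define the blocks
$$B_j=[t_{j-1}+b,\,t_j-b]\times\{|y|\le n^{(1+\chi)/2+\delta}\}.$$
Let $g_j$ be the rigid motion that sends $(t_{j-1},0)$ to $(t_{j-1},\varphi(t_{j-1}))$ and whose linear part is the plane rotation taking $e_1$ to the direction of $(1,v_j)$. Expanding in $v_j$, we have on $B_j$
$$g_j(t,y)=\Bigl(t-\tfrac12|v_j|^2(t-t_{j-1})-v_j\cdot y,\ \ y+\varphi(t)\Bigr)+O(n^{0.8\chi}). \tag{2.4}$$
Indeed, the remainder is $O(\alpha^3n+\alpha^2|y|)=O(n^{(3\chi-1)/2+9\delta})$, and $(3\chi-1)/2\le2\chi/3$. The first coordinate moves by $O(n^{\chi+6\delta})=o(b)$. Thus $g_jB_j$ lies between the hyperplanes $t=t_{j-1}+b/2$ and $t=t_j-b/2$.

We now construct the coupling. Let $U(\xi)$ consist of $(\xi_z)_{z_1\notin I}$ together with, for each block inside $I$, the restriction of $\rho$ to pairs of points of $B_j$ at distance at most $1$. Define $U^*(\xi)$ in the same way, using $\rho(g_j\cdot,g_j\cdot)$ on $B_j$.

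By locality, the components of $U$ are independent, and so are those of $U^*$. By isotropy, $U$ and $U^*$ therefore have the same law. Given $\xi$, sample $\xi'$ from $\mathbb P$ conditioned on $U^*(\xi')=U(\xi)$. Then $\xi'$ has law $\mathbb P$. Moreover, $g_j$ carries $\rho$-lengths of curves in $B_j$ to $\rho'$-lengths. This also holds for blocks outside $I$, where $g_j$ is the identity.

Let $p_j^\pm=(t_j\pm2b,Y(t_j\pm2b))$, except that $p_0^-=0$ and $p_N^+=ne_1$. Let $g_0$ and $g_{N+1}$ be the identity. By (2.3), the piece of $\gamma$ from $p_{j-1}^+$ to $p_j^-$ lies in $B_j$. Apply $g_j$ to this piece, and join $g_jp_j^-$ to $g_{j+1}p_j^+$ by a $\rho'$-geodesic, for $0\le j\le N$. This defines $\tilde\gamma$. The joining geodesics have diameter $O(b)$, so the claim about the location of $\tilde\gamma$ follows from (2.3) and (2.4).

Only the lengths of the gaps have changed. The old gap vector $p_j^+-p_j^-$ has first coordinate in $[2b,4b]$ and transversal part $O(bn^{-\chi/8})$. The new gap vector differs from it by $(\lambda_j,\zeta_j)$, where $\lambda_j=O(n^{\chi+6\delta})$ and $\zeta_j=O(\alpha b+n^{0.8\chi})=O(n^\chi)$. Its Euclidean length therefore changes by
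$$\lambda_j+O\bigl(n^{\chi+6\delta-\chi/4}+n^{7\chi/8}+n^{2\chi+12\delta}/b\bigr)=\lambda_j+O(n^{7\chi/8}).$$
By (2.2), replacing Euclidean lengths by $\rho$- and $\rho'$-distances adds an error $O(b^\chi+n^{\chi/2})=O(n^{3\chi/4})$.

For both paths, the first coordinates of the pieces and the gaps sum to $n$. So $\sum\lambda_j$ is the total first coordinate lost by the pieces. By (2.4) and (2.3),
$$\sum_j\lambda_j=\mathcal E_\varphi+O\bigl(n^{0.8\chi}+\alpha^2b+\alpha bn^{-\chi/8}\bigr)=\mathcal E_\varphi+O(n^{7\chi/8}).\qquad∎$$

### 2.4. Conditional fluctuations

Choose $\ell=2^{-i_*}n\in[n^{1-\delta},2n^{1-\delta})$. For $0\le i\le i_*$, the intervals of *level $i$* are the half-open dyadic subintervals of $[0,n)$ of length $2^i\ell$.

The *slab* of such an interval $I$ is the set of indices $z$ with $z_1\in I$. Indices with $z_1<0$ are added to the first slab of each level, and those with $z_1\ge n$ to the last. We write $\mathbb P_I$, $\mathbb E_I$ and $\operatorname{Var}_I$ for integration over the slab, with the other coordinates fixed. At level $i_*$ we have $\mathbb E_I=\mathbb E$.

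Put $s_i=A\ell^\chi2^{\beta i}$, where $A\ge1$ is a large constant depending on the model. Then $n^{0.99\chi}\le s_i\le An^\chi$.

**Proposition 2.5.** *For every interval $I$ of level $i\le i_*$, we can write $T-\mathbb E_IT=Z+R$, where*
$$\mathbb E_I\,e^{\pm Z/s_i}\le e\quad\text{almost surely},\qquad \mathbb ER^2\le n^{5(i+1)}\mathbb P(G^c).$$

*Proof of Theorem 2.3.* Apply the proposition at level $i_*\le\log_2n$. Then $\mathbb ER^2$ is negligible and $s_{i_*}\le Cn^{\chi-\delta(\chi-\beta)}$. Markov's inequality and Lemma 2.1 finish the proof. ∎

We prove Proposition 2.5 by induction on $i$.

*The levels $i\le m$.* Suppose that $\xi,\xi'\in G$ differ only in the slab of $I=[t_-,t_+)$. Let $p$ and $q$ be the first points of $\gamma$ on the hyperplanes $t=t_--b$ and $t=t_++b$. Take instead $p=0$ if $t_-=0$, and $q=ne_1$ if $t_+=n$.

By (2.3), the parts of $\gamma$ before $p$ and after $q$ have the same length in both metrics, and $|p-q|\le2|I|$. Thus (2.2) gives $T'\le T+C\ell^\chi$, and the reverse inequality holds by symmetry.

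For large $A$, it follows that $|T-\mathbb E_IT|\le s_i$ on the event $G\cap\{\mathbb P_I(G^c)\le1/n\}$. Let $Z$ equal $T-\mathbb E_IT$ on this event and $0$ elsewhere. Then $\mathbb ER^2\le\Lambda^2n^2(n+1)\mathbb P(G^c)$, as required.

For the higher levels, we combine decompositions with the following lemma.

**Lemma 2.6.** *Let $I$ be the disjoint union of $I_1,\dots,I_N$. Suppose that $T-\mathbb E_{I_j}T=Z_j+R_j$ with $\mathbb E_{I_j}e^{\pm Z_j/s}\le e$. Then $T-\mathbb E_IT=Z+R$ with $\mathbb E_Ie^{\pm Z/s}\le e^N$ and $\|R\|_2\le\sum\|R_j\|_2$.*

*Proof.* Let $Q_j=\mathbb E_{I_1}\cdots\mathbb E_{I_{j-1}}$, and set $Z=\sum Q_jZ_j$ and $R=\sum Q_jR_j$. The sum $Z+R$ telescopes to $T-\mathbb E_IT$. The term $Q_jZ_j$ does not depend on the first $j-1$ slabs, and $\mathbb E_{I_j}e^{\pm Q_jZ_j/s}\le e$ by Jensen's inequality. Integrate over $I_1,I_2,\dots$ in this order. ∎

### 2.5. The inductive step

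Fix $I$ of level $i>m$, and assume Proposition 2.5 at all lower levels. Put
$$L=|I|,\qquad s'=s_{i-k},\qquad s''=s_{i-m},\qquad w=\sqrt{Ls''},\qquad W=100Kw.$$
By (2.1), $s'\ge K^9s''$. Also $w\ge n^{(1+\chi)/2-0.8\delta}$, so $b=o(w)$.

Let $\mathcal J$ be the set of the $K$ subintervals of $I$ of level $i-k$. We use three kinds of decompositions:

- the decomposition of $T-\mathbb E_JT$ for each $J\in\mathcal J$;
- the decomposition of $T-\mathbb E_IT$ given by Lemma 2.6 for the $D$ subintervals of level $i-m$;
- the decomposition of $T-\mathbb E_IT$ given by Lemma 2.6 for the two halves of $I$.

Call a configuration outside the slab of $I$ *typical* if $\mathbb P_I(G^c)\le n^{-2}$ and $\mathbb E_IR^2\le n^{-2}$ for each of these $K+2$ remainders. By Markov's inequality,
$$\mathbb P(\text{not typical})\le Cn^{5i+2}\,\mathbb P(G^c). \tag{2.5}$$

The next three lemmas hold for almost every typical configuration, which we now fix. For any bend in $I$, or in a subinterval of $I$, both $\xi$ and $\xi'$ in Lemma 2.4 have conditional law $\mathbb P_I$.

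Since $D\le d$, the second decomposition gives
$$\mathbb P_I\bigl(|T-\mathbb E_IT|>(d+u+1)s''\bigr)\le2e^{-u}+n^{-2},\qquad u\ge0. \tag{2.6}$$

Let $\hat Y$ be $Y$ minus the affine function that agrees with $Y$ at the endpoints of $I$. For a unit vector $\theta\in\mathbb R^{d-1}$, call $\xi$ *straight in direction $\theta$* if $\xi\in G$ and $|\theta\cdot\hat Y|\le W$ on $I$. The dimension enters through the following lemma.

**Lemma 2.7.** *There is a unit vector $\theta$, depending only on the fixed configuration, such that $\xi$ is straight in direction $\theta$ with $\mathbb P_I$-probability at least $1-K^{-5}$.*

*Proof.* Let $J$ be a dyadic subinterval of $I$ of length $2^{-j}L\ge2n^{1-3\delta}$. Let $M_J$ be the value of $Y$ at the midpoint of $J$ minus the average of its values at the endpoints. Put
$$u=3d+j,\qquad \lambda^2=(d+u+2)|J|s''.$$
For a unit vector $\nu$, let $\varphi$ be the tent function on $J$ with midpoint value $-\lambda\nu$. Its slopes are $O(\sqrt{\log n}\;n^{(\chi-1+3\delta)/2})$, so it is a bend. Its cost is
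$$\mathcal E_\varphi=\frac{2\lambda^2-4\lambda\,\nu\cdot M_J}{|J|}.$$
If $\nu\cdot M_J>\lambda$, this cost is less than $-2(d+u+2)s''$. If also $\xi,\xi'\in G$, then Lemma 2.4 gives $T'<T-2(d+u+1)s''$. By (2.6),
$$\mathbb P_I(\nu\cdot M_J>\lambda)\le4e^{-u}+4n^{-2}. \tag{2.7}$$

Sum this over a $\frac12$-net of the unit sphere with at most $5^d$ points, and over all $J$. Outside an event of probability $e^{-d}$, every $J$ satisfies $|M_J|\le2\lambda$, and hence
$$\frac{|M_J|}{\sqrt{d-1}}\le5\sqrt{1+j}\;2^{-j/2}w .$$

Now let $\theta$ be uniform on $\{\pm(d-1)^{-1/2}\}^{d-1}$, independently of $\xi$. By Hoeffding's inequality, we have
$$|\theta\cdot M_J|\le5K(1+j)2^{-j/2}w\qquad\text{for all }J,$$
except on a further event of probability at most $\sum_j2^{j+1}e^{-K^2(1+j)/2}\le4e^{-K^2/2}$.

The piecewise affine interpolation of $\hat Y$ on the finest grid is the sum of the tent functions on the intervals $J$ with heights $M_J$. Its $\theta$-component is therefore at most $5Kw\sum_j(1+j)2^{-j/2}<60Kw$ in absolute value. On $G$, by (2.3), the interpolation error is $O(n^{(1+\chi-3\delta)/2})=o(w)$.

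The total failure probability is at most $e^{-d}+4e^{-K^2/2}+n^{-2}\le K^{-5}$. By Fubini's theorem, some fixed $\theta$ satisfies the same bound. ∎

For $J\in\mathcal J$, call two paths *$J$-separated* if no index in the slab of $J$ is within distance $r$ of both. Let $\mathcal B_J$ be the event that there do not exist two $J$-separated paths from $0$ to $ne_1$, each of length at most $T+\Delta$. Here $\Delta=c_1s'/K$.

**Lemma 2.8.** *For a suitable absolute constant $c_1$, we have $\sum_{J\in\mathcal J}\mathbb P_I(\mathcal B_J)\le9$.*

*Proof.* Let $\tau_0<\dots<\tau_K$ be the endpoints of the intervals in $\mathcal J$. Let $\psi$ vanish outside $I$ and be affine on each $J\in\mathcal J$, with
$$\psi(\tau_j)=10W\,j(K-j).$$
Its slopes are at most $10WK^2/L\le\alpha$ in absolute value. Apply Lemma 2.4 to $\varphi=\psi\theta$. With probability at least $1-2K^{-5}$, both $\xi$ and $\xi'$ are straight in direction $\theta$. Call this event $\mathcal S$.

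*Separation.* Suppose that $\mathcal S$ holds, that $J$ is neither the first nor the last interval of $\mathcal J$, and that $\tilde\gamma$ and $\gamma'$ are not $J$-separated. By Lemma 2.4 and (2.3), there is $t\in J$ with
$$Y(t)+\varphi(t)-Y'(t)=O(b)=o(w).$$
Hence $|\tilde\psi(t)|\le3W$, where $\tilde\psi$ is $\psi$ plus the $\theta$-component of the difference of the chords of $Y$ and $Y'$ over $I$.

The increments of $\tilde\psi$ over successive intervals of $\mathcal J$ decrease in steps of $20W$. So at most one increment is smaller than $10W$ in absolute value. On the run of intervals with increments at least $10W$, the set $\{|\tilde\psi|\le3W\}$ meets at most two intervals. The same is true on the run with increments at most $-10W$. Counting also the first and last intervals, we find that $\tilde\gamma$ and $\gamma'$ are $J$-separated for all but seven $J\in\mathcal J$.

*Length.* The slopes of $\psi$ over $\mathcal J$ sum to zero, so we may replace $Y$ by $\hat Y$ in $\mathcal E_\varphi$. On $\mathcal S$, this gives
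$$\mathcal E_\varphi\le\frac{20W^2K^3+50W^2K^4}{L}\le7\cdot10^5K^6s''.$$
So on $\mathcal S$, the $\rho'$-length of $\tilde\gamma$, and hence $T'$, is at most $T+K^7s''\le T+s'/K^2$.

We also need to bound $T$ in terms of $T'$. The Efron–Stein inequality and the first decompositions give $\operatorname{Var}_IT\le c_2Ks'^2$. Since $T$ and $T'$ have the same conditional law, the Cauchy–Schwarz inequality on $\mathcal S^c$ yields
$$\mathbb E_I(T-T')_+=\mathbb E_I(T'-T)_+\le\frac{s'}{K^2}+2\sqrt{c_2Ks'^2}\,\sqrt{2K^{-5}}=\frac{c_3s'}{K^2}.$$
Thus $T\le T'+c_3s'/K$, except with probability at most $1/K$.

Take $c_1=c_3+1$. With probability at least $1-2/K$, the configuration $\xi'$ lies in at most seven of the events $\mathcal B_J$. Hence $\sum_J\mathbb P_I(\mathcal B_J)\le7+2$. ∎

**Lemma 2.9.** *We have $\operatorname{Var}_IT\le c_4k^2s'^2$.*

*Proof.* Fix $J\in\mathcal J$ and the coordinates outside its slab. Put $F(t)=\mathbb P_J(T\le t)$ and $\pi=\mathbb P_J(\mathcal B_J)$. Note that $T$ depends on finitely many coordinates.

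On $\{T\le t-\Delta\}\setminus\mathcal B_J$, there are two $J$-separated paths of length at most $t$. They provide disjoint certificates for the event $\{T\le t\}$. By the van den Berg–Kesten–Reimer inequality, $F(t-\Delta)-\pi\le F(t)^2$. Therefore
$$F(t)(1-F(t))\le F(t)-F(t-\Delta)+\pi. \tag{2.8}$$

Let $a=s'\log K$. Let $\bar T$ be the point of $[\mathbb E_JT-a,\mathbb E_JT+a]$ closest to $T$, and let $\bar T^*$ be a conditionally independent copy. Integrating (2.8) over this interval gives $\frac12\mathbb E_J|\bar T-\bar T^*|\le\Delta+2a\pi$. Since $|\bar T-\bar T^*|\le2a$, we get
$$\operatorname{Var}_J\bar T\le2a\Delta+4a^2\pi .$$

Write $T-\mathbb E_JT=Z+R$ as in the first decomposition. Then $|T-\bar T|\le(|Z|-a)_++|R|$ and $\mathbb E_J(|Z|-a)_+^2\le4es'^2/K$. Hence
$$\operatorname{Var}_JT\le4a\Delta+8a^2\,\mathbb P_J(\mathcal B_J)+\frac{16es'^2}{K}+4\,\mathbb E_JR^2 .$$
Now apply the Efron–Stein inequality $\operatorname{Var}_IT\le\sum_J\mathbb E_I\operatorname{Var}_JT$, together with Lemma 2.8. ∎

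*End of the proof of Proposition 2.5.* Take the third decomposition $T-\mathbb E_IT=Z+R$. It satisfies $\mathbb E_Ie^{\pm Z/s_{i-1}}\le e^2$. For a typical configuration, Lemma 2.9 and Chebyshev's inequality give
$$p:=\mathbb P_I(|Z|>s_{i-1}/2)\le c_5k^22^{-2\beta k},$$
where $c_5\ge1$ does not depend on $c_0$.

We have $s_{i-1}/s_i=2^{-\beta}\le1-\beta/2$. By Hölder's inequality,
$$\mathbb E_Ie^{\pm Z/s_i}\le e^{1/2}+e^2p^{\beta/2}.$$
Since $c_0\le\beta^2k\le2c_0$ and $\beta^{-2\beta}\le3$, we have $p^{\beta/2}\le6\sqrt{c_5}\,c_02^{-c_0}$. We fix $c_0$ so large that this is at most $e^{-2}$. Then
$$\mathbb E_Ie^{\pm Z/s_i}\le e^{1/2}+1<e .$$

For configurations that are not typical, replace $Z$ by $0$ and $R$ by $T-\mathbb E_IT$, which is at most $\Lambda n$ in absolute value. By (2.5), the new remainder satisfies
$$\mathbb ER^2\le Cn^{5i+4}\mathbb P(G^c)\le n^{5(i+1)}\mathbb P(G^c).$$
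All the lower bounds imposed on $n$ were independent of $i$ and $I$. This completes the induction, and with it the proof of Theorem 1.1. ∎

## 3. Applications

### 3.1. Horofunctions

A *horofunction* of $\rho$ is a pointwise limit of functions $\rho(\cdot,z_k)-\rho(0,z_k)$ with $|z_k|\to\infty$. Newman's straightness argument [17] converts Theorem 1.1 into a statement about all horofunctions simultaneously.

**Theorem 3.1.** *Let $\rho$ be an isotropic random metric, and let $\chi_d<\chi<1$. Almost surely there is a finite $C$ such that, for every horofunction $h$, there is a unit vector $\nu$ with*
$$|h(x)+\mu\,\nu\cdot x|\le C|x|^{2\chi/(1+\chi)}\qquad\text{for all }|x|\ge1 .$$

*Proof.* Take $\mu=1$. The estimate (2.2) holds for any admissible exponent. By the Borel–Cantelli lemma, there is a random $C$ such that $|\rho(p,q)-|p-q||\le CR^\chi$ for all $R\ge1$ and $p,q\in B(0,R)$.

Pass to a subsequence along which $z_k/|z_k|\to\nu$, and put $R=|x|^{2/(1+\chi)}$. Let $\{p,q\}=\{0,x\}$, in either order. Let $p_j$ be the first point at Euclidean distance $2^jR$ from $p$ on a geodesic from $p$ to $z_k$. Replace the last $p_j$ with $2^jR\le|z_k-p|$ by $z_k$, and stop there. Then
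$$|p_j-p|+|p_{j+1}-p_j|\le|p_{j+1}-p|+C(2^jR)^\chi .$$
So the angle between $p_j-p$ and $p_{j+1}-p$ is at most $C(2^jR)^{(\chi-1)/2}$. Summing over $j$ gives $|(p_0-p)/R-\nu|\le CR^{(\chi-1)/2}$ for large $k$. Hence
$$\rho(q,z_k)-\rho(p,z_k)\le\rho(q,p_0)-\rho(p,p_0)\le-\nu\cdot(q-p)+C|x|R^{(\chi-1)/2}+\frac{|x|^2}{2R}+CR^\chi .$$
Each error term is $O(R^\chi)$. The two orders of $p$ and $q$ give the two required inequalities. ∎

### 3.2. Directed polymers

Let $V_1,V_2,\dots$ be stationary continuous random fields on $\mathbb R^{d-1}$ with $|V_t|\le\Lambda$. Suppose that $V_t(y)$ depends only on the $\xi_{(t,z)}$ with $|z-y|\le r$. No isotropy is assumed.

Let $S$ be a random walk from $0$ with standard Gaussian steps. For a set $\mathcal A$ of paths, put
$$\mathcal Z(\mathcal A)=E^S\Bigl[1_{\mathcal A}\exp\sum_{t=1}^nV_t(S_t)\Bigr].$$
Let $T=-\log\mathcal Z(\text{all paths})$ be the free energy, and let $\langle\cdot\rangle$ denote the Gibbs measure. Since $\Lambda$ is arbitrary, every positive temperature is allowed. For lattice polymers, a logarithmic improvement on the exponent $1/2$ was obtained in [2].

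**Theorem 3.2.** *If $\chi_d<1/2$, there is $C=C(d,\Lambda,r)$ such that*
$$\mathbb E\exp\Bigl(\frac{|T-\mathbb ET|}{Cn^{\chi_d}\log^2n}\Bigr)\le2e\qquad\text{for all }n\ge2 .$$

*Proof.* By appending fields equal to zero, we may assume that $n$ is a power of two. Take $\beta=\chi_d$, let $\ell$ be a power of two in $[\log^2n,2\log^2n)$, and put $s_i=A\ell2^{\beta i}$. It suffices to prove Proposition 2.5 for large $n$, with $G=X$ and $R=0$.

The levels $i\le m$ follow from $|T-\mathbb E_IT|\le2\Lambda(|I|+1)$. For the inductive step, we make the following changes to Sections 2.3 and 2.5.

*Bending.* Let $\varphi$ be piecewise affine with integer breakpoints, vanishing outside the interior of $I$. No restriction on slopes or gaps is needed. The fields $V'_t=V_t(\cdot-\varphi(t))$ have the same joint law as the $V_t$. Sampling each changed row of $\xi'$ conditionally on $V'_t$ gives the coupling. Define $\mathcal E_\varphi$ with $Y=S$. A Gaussian change of variables gives the exact identity
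$$\mathcal Z'(\mathcal A+\varphi)=e^{-T}\langle1_{\mathcal A}\,e^{-\mathcal E_\varphi}\rangle. \tag{3.1}$$

*Lemma 2.7.* Use all dyadic subintervals $J$ of length at least $2$. If $T$ and $T'$ are both within $(d+u+1)s''$ of $\mathbb E_IT$, then (3.1) shows that the event $\nu\cdot M_J>\lambda$ has Gibbs probability at most $e^{-2s''}\le n^{-2}$. Thus (2.7) holds for the averaged measure $\mathbb E_I\langle\cdot\rangle$. The rest of the proof applies to this measure, with no interpolation error. By Markov's inequality, with $\mathbb P_I$-probability at least $1-2K^{-5}$, the paths that are straight in direction $\theta$ have Gibbs mass at least $1/2$.

*Lemma 2.8.* Paths leaving $B(0,n^2)$ always have Gibbs mass less than $1/4$. Classify the remaining straight paths by the integer parts of $\theta\cdot S$ at the two endpoints of $I$. There are $O(n^4)$ classes, so on the event just described, some class $\mathcal A$ satisfies $-\log\mathcal Z(\mathcal A)\le T+5\log n$. On $I$, the $\theta$-components of all paths in $\mathcal A$ lie within $W+1$ of a single affine function.

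Let $\mathcal A'$ be such a class for $\xi'$. We use $\mathcal A+\varphi$ and $\mathcal A'$ in place of $\tilde\gamma$ and $\gamma'$, and $-\log\mathcal Z'$ in place of length. Two sets of paths are called $J$-separated if no index $(t,z)$ in the slab of $J$ satisfies $|S_t-z|\le r$ for a path from each set. Since $w\to\infty$ and $\log n=o(s'')$, both parts of the proof hold, with (3.1) replacing Lemma 2.4 and with a larger absolute constant $c_3$.

*Lemma 2.9.* Apply the van den Berg–Kesten–Reimer inequality to the event that the paths staying in $B(0,2n^2)$ have $-\log\mathcal Z\le t$. This event depends on finitely many coordinates and is contained in $\{T\le t\}$. Hence (2.8) holds.

The remainder of the induction is unchanged. ∎

*Remark.* Symmetry was used only to bend the medium and, in the metric case, to identify the limit shape as a ball and compare the mean distance with it. It is natural to ask how far the conclusion extends.

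**Question.** Does the fluctuation exponent of classical first passage percolation on $\mathbb Z^d$ tend to zero? In the isotropic case, is it $O(1/d)$?
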